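\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\tOh}{\widetilde{O}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\ext}{\mathrm{ext}}

\title{An Almost-Linear-Time $(1+o(1))$-Approximation\\ for Longest Common Subsequence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well the Longest Common Subsequence (LCS) of two strings of length $n$ can be approximated in close to linear time. Bringmann, Cohen-Addad, and Das achieved ratio $\tOh(n^{0.4})$ in linear time, and Nosatzki improved this to $\exp(\log n/(\log\log n)^{\Omega(1)})$. Ratio $1+\varepsilon$ was recently reached by Mao and Rubinstein, in time $n^2/2^{\log^{\Omega(1)}n}$. Edit distance now has an almost-linear-time approximation scheme, but for LCS not even a constant ratio was known in truly subquadratic time.

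We give a randomized algorithm that runs in time $n^{1+o(1)}$ and with high probability finds a common subsequence whose length is a $1-o(1)$ fraction of the optimum. It needs no assumption on the alphabet or on the length of the LCS.
\end{abstract}

\section{Introduction}

Let $L=L(x,y)$ be the length of a longest common subsequence (LCS) of two strings $x,y$ of length $n$. Dynamic programming computes $L$ in time $O(n^2)$~\cite{WF74}, and under the Strong Exponential Time Hypothesis the exponent cannot be lowered~\cite{ABW15,BK15}. Much work has therefore gone into approximating LCS and its companion problem, edit distance.

For edit distance, polylogarithmic~\cite{AKO10} and then constant~\cite{AN20} ratios were obtained in time $n^{1+\delta}$ for any fixed $\delta>0$. A recent preprint by OpenAI~\cite{OAI26} achieves ratio $1+\varepsilon$ in time $n^{1+o(1)}$. Such results do not settle LCS: an error of $\varepsilon n$ is acceptable for the distance of two dissimilar strings, but it exceeds $L$ as soon as $L=o(n)$.

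For LCS, the elementary linear-time ratio $O(\sqrt n)$ was lowered to $O(n^{0.498})$ by Hajiaghayi et al.~\cite{HSSS19}. Bringmann, Cohen-Addad, and Das~\cite{BCD21} obtained ratio $\tOh(n^{2\delta/5})$ in time $O(n^{2-\delta})$ for every $0<\delta\le 1$. Nosatzki~\cite{Nos21} reached $\exp(\log n/(\log\log n)^{\Omega(1)})$ in linear time, using the sublinear algorithm of Andoni et al.~\cite{ANSS22} for the longest increasing subsequence (LIS). As far as we know, this is the best ratio known for general inputs even in time $n^{1.99}$. Better ratios are known when $L$ is close to $n$~\cite{RSSS19} or the alphabet is binary~\cite{HL22}. At the other end of the tradeoff, Mao and Rubinstein~\cite{MR26} achieve ratio $1+\varepsilon$ in time $n^2/2^{\log^{\Omega(1)}n}$.

\subsection{Our Contribution}

We show that the approximation ratio and the exponent of the running time can tend to $1$ simultaneously.

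\begin{theorem}\label{thm:main}
Let $\varepsilon_n=(\log\log n)^{-1/40}$. There is a randomized algorithm that, given strings $x,y$ of length $n$, runs in time $n^{1+O(\varepsilon_n)}$ and with high probability outputs a common subsequence of length at least $(1-O(\varepsilon_n))\,L(x,y)$.
\end{theorem}

This compares with earlier work as follows.
\begin{enumerate}
\item For every time budget $n^{2-\delta}$ with fixed $0<\delta<1$, the ratio drops from $\tOh(n^{2\delta/5})$~\cite{BCD21} and $n^{o(1)}$~\cite{Nos21} to $1+o(1)$.
\item For every fixed ratio $1+\varepsilon$, the running time drops from $n^{2-o(1)}$~\cite{MR26} to $n^{1+o(1)}$.
\end{enumerate}
The result is asymptotic, and $\varepsilon_n$ decays very slowly. We claim no improvement over~\cite{Nos21} when the budget is exactly $O(n)$.

Andoni et al.~\cite{ANSS22} asked whether an LIS of length at least $\lambda n$ can be $(1+\varepsilon)$-approximated in time $n^{o(1)}/\lambda$. Our proof gives this bound for the number of queries.

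\begin{corollary}\label{cor:lis}
Given $\lambda>0$ and a sequence in $[n]^n$ whose LIS has length at least $\lambda n$, this length can be estimated within a factor $1+o(1)$, with high probability, from an expected number of $n^{o(1)}/\lambda$ non-adaptive queries.
\end{corollary}

\section{Technical Overview}

A common subsequence is an increasing chain among the $M$ matching pairs of $x$ and $y$. Since $M\le 2nL$, we can afford to inspect slightly more than a $1/L$ fraction of them. We organize the search in $d\approx\log_R L$ levels, where $R$ is slightly superpolylogarithmic. For a box $B$, that is, a pair of substrings, level $j$ asks what fraction of a chain of length $R^j$ can be found in $B$. This is a longest path problem in a small graph with $R$ layers, whose edges are boxes of level $j-1$. We would like to evaluate only about a $1/R$ fraction of these edges. Such a sample suffices to evaluate a given distribution over paths, but not to find a good one.

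We therefore compute estimates that increase over \emph{rounds}. In round $t$, a box reads all estimates of the level below from rounds before $t$, but only a sample from round $t$. With $T$ rounds the overhead is about $R^T$. It is easy to move progress up by one level per round, but this needs $T=d$ and saves nothing. We show that $T=o(d)$ rounds suffice.

Two estimators work together. The first chooses a maximum-entropy distribution over paths that is consistent with the earlier rounds. It passes almost all progress upwards without delay, except when it loses entropy. Such a loss can be interpreted as an attenuation of the progress, and it takes a total loss of order $\log d$ to block one round completely (Lemma~\ref{lem:particle}). We would thus be done if each level had entropy $o(\log d)$. However, box corners need relative precision about $1/d$, which already costs $\log d$ bits.

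The second estimator overcomes this. It splits the $R$ layers recursively and ignores a small margin around every cut. It then need not find the vertex of the optimal path at a cut, but only some vertex that reconnects to this path within the margin. The entropies of these tasks telescope over the scales. The resulting loss is much smaller than $\log d$, but the guarantee covers only a few rounds. We show that this is enough to limit the attenuation during the few periods in which the first estimator loses much entropy.

\subparagraph*{Comparison with Previous Approaches.}
We share the bound $M\le 2nL$ and the use of subsampling with~\cite{BCD21}. Viewing LCS as a sublinear-time problem on the matching pairs is the idea of~\cite{Nos21}. Sampling along a hierarchy of intervals goes back to~\cite{AKO10}, and repeated improvement of recursive estimates to~\cite{SS17}. Closest to our work is~\cite{OAI26}, which also refines tables in rounds, predicts from earlier rounds by an entropy-regularized rule, and makes few calls within the current round. Both~\cite{MR26} and~\cite{OAI26} exploit that at most scales an optimal alignment stays close to a predictable line. A chain of length $n^{0.9}$ can be irregular at every scale, and our analysis uses no such regularity.

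Entropy regularization of edge marginals is known from online learning~\cite{KWK10}, and our second estimator uses an update in the style of Cover~\cite{Cov84}. The tradeoff in Lemma~\ref{lem:particle} resembles the one behind the distributed vertex cover algorithm of~\cite{BCS17}.

\subparagraph*{Organization of the Paper.}
Section~\ref{sec:prelim} fixes notation and parameters. Section~\ref{sec:tools} constructs the estimators and shows how fast progress travels through many levels. Section~\ref{sec:algo} applies these tools to LCS.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$ and $\log=\log_2$, and assume that $n$ is sufficiently large. Symbols fit in a machine word. ``With high probability'' (w.h.p.) means with probability at least $1-n^{-c}$ for any desired constant $c$.

\subparagraph*{Matching Pairs.}
A \emph{matching pair} is a point $(i,j)$ with $x[i]=y[j]$. Their number $M$ can be computed in time $\tOh(n)$. A \emph{chain} is a sequence of matching pairs that strictly increases in both coordinates, so $L$ is the length of a longest chain. We use two known facts.

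\begin{lemma}[\cite{HS77}; \cite{BK18,BCD21}]\label{lem:known}
The length $L$ can be computed in time $\tOh(n+M)$. Moreover, $L\ge M/(2n)$.
\end{lemma}

\subparagraph*{Parameters.}
Throughout the paper we set
\begin{gather*}
\Lambda=\lceil\log\log n\rceil,\qquad a=\lfloor\Lambda^{1/20}\rfloor,\qquad m=2^{a^2},\qquad R=m^{\Lambda},\qquad Q=R^{a^2},\\
h=\big\lceil\sqrt{\log_R n}\,\big\rceil,\qquad \ell=\lceil h/a\rceil,\qquad T=3\ell h,\qquad \xi=4^{-\Lambda},\qquad \Gamma=\ln(3/\xi).
\end{gather*}
There will be at most $h^2$ levels and $T+1$ rounds, and $\xi$ is the precision of our tables. Note that
\[ \ln h=\Theta(\Lambda),\quad \Gamma\le2\Lambda,\quad \xi=\Theta(\log^{-2}n),\quad \log n\le R^{1/a^2},\quad \log Q=a^4\Lambda,\quad R^T=n^{O(1/a)}. \]
Also $\Lambda^{O(1)}=o(2^a)$ and $2^{\Lambda^{O(1)}}\le n^{1/a}$. In particular, $Q^{O(1)}\le n^{1/a}$.

\subparagraph*{Flows and Entropy.}
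A \emph{layered graph} of length $r$ has vertex layers $0,\dots,r$, a single source in layer $0$, a single sink in layer $r$, and possibly parallel edges from each layer to the next. A \emph{path} goes from source to sink unless stated otherwise. We discard vertices and edges that lie on no path. A \emph{flow} is a convex combination of edge indicator vectors of paths. For edge weights $w$, let $\opt(w)$ be the largest \emph{average} edge weight of a path. Every flow $p$ satisfies $\langle p,w\rangle\le r\cdot\opt(w)$.

For flows $p,p'$ let $\Ent(p)=-\sum_e p(e)\ln p(e)$ and $\KL(p'\|p)=\sum_e p'(e)\ln(p'(e)/p(e))$. Suppose that $f$ is $\Ent$ plus a linear function, and that $p$ maximizes $f$ over a polytope of flows. First-order optimality gives the Pythagorean inequality~\cite{Csi75}
\begin{equation}\label{eq:pyth}
f(p')\le f(p)-\KL(p'\|p)\qquad\text{for all $p'$ in the polytope.}
\end{equation}

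\section{New Basic Tools}\label{sec:tools}

A \emph{profile} is a nondecreasing real sequence $X=(X^t)$ indexed by the integers $t\le T$, called \emph{rounds}. The next definition describes what one level of our algorithm achieves. Let $H=Ca^4\Lambda$ and $\kappa=Ca^5$ for a sufficiently large constant $C$.

\begin{definition}\label{def:follow}
Let $\Ex_i$ denote the average over $i\in[r]$. A profile $X$ \emph{follows} the profiles $X_1,\dots,X_r$ if both of the following hold.
\begin{enumerate}
\item[(F1)] There are numbers $\psi_{i,t}\ge0$ with $\Ex_i\sum_t\psi_{i,t}\le H$ such that for all $t$ and all $\beta\in[1/\Lambda,1/2]$,
\[ X^t\ge \Ex_i\Big[X_i^{t-1}+(1-2\beta)\,e^{-\psi_{i,t}/\beta}\,(X_i^t-X_i^{t-1})\Big]. \]
\item[(F2)] For all rounds $t_0<t_1<\dots<t_s$ with $s\le\Lambda^{15}$, and all reals $b_i$ with $\xi\le X_i^t-b_i\le2$ for $t_0\le t\le t_s$,
\[ \sum_{\nu=1}^s\ln\big(X^{t_\nu}-\Ex_i b_i\big)\ge\sum_{\nu=1}^s\Ex_i\ln\big(X_i^{t_\nu}-b_i\big)-\kappa. \]
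\end{enumerate}
\end{definition}

Taking $\beta=1/2$ in (F1) gives
\begin{equation}\label{eq:lag}
X^t\ge\Ex_i X_i^{t-1}.
\end{equation}
The relation is preserved if all profiles are raised by the same constant or delayed by the same number of rounds. By concavity of the logarithm, it holds whenever $X^t\ge\Ex_iX_i^t$ for all $t$.

\subsection{Sparse Estimators}

The graphs given to our estimators have length $R$ and at most $D$ vertices and edges, where $Q\le D\le Q^{O(1)}$. Each vertex $c$ has a \emph{position} $\mathrm{pos}(c)\in\{0,\dots,n\}$. Positions do not decrease along edges, and all nonzero distances between positions are within a factor $Q$ of each other. The \emph{range} of an edge, or of a pair of vertices $(c,c')$ with $c'$ reachable from $c$, is the integer interval $(\mathrm{pos}(c),\mathrm{pos}(c')]$ between its endpoints.

The \emph{anchor} of an edge or pair is the leftmost longest dyadic interval in its range. If the range is empty, it gets a private anchor of its own. Consecutive pieces of a path have distinct anchors, so a flow puts total weight at most $1$ on the edges with a given anchor. A position is \emph{near} an interval $I$ if it is within distance $4|I|$ of $I$. All positions of a range are near its anchor, and each position is near $O(1)$ dyadic intervals of each length.

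An \emph{estimator} receives such a graph and a sequence of weight functions, and outputs one number for each weight function. We call it \emph{sparse} if its coins determine a set of \emph{live} positions in $[n]$, independent of the input and computable in time $n^{1+O(1/a)}$, such that:
\begin{itemize}
\item each position is live with probability at most $R^{-1+O(1/a)}$;
\item each output is computed in time $n^{O(1/a)}$, reading only the earlier weight functions and the current weights of edges whose whole range is live.
\end{itemize}
Coins for private anchors are drawn when first needed and then stored. Our first goal is the following lemma.

\begin{lemma}[One Level]\label{lem:level}
Let the weights $F^t(e)\in[0,1]$ be multiples of $\xi$, nondecreasing in $t$, and zero for $t<0$. There is a sparse estimator whose outputs $Z^t$ have the same three properties, and which w.h.p.\ satisfies the following. We have $Z^t\le\opt(F^t)$ for all $t\le T$, and for every path $e_1,\dots,e_R$ the profile $Z+4\xi$ follows $F(e_1),\dots,F(e_R)$.
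\end{lemma}

Both estimators below maximize $\Ent$ plus a linear function over a polytope, and we describe them with the exact maximizer $p$. The objective is strongly concave, so the ellipsoid method~\cite{GLS88} finds in time $Q^{O(1)}$ a nonnegative rational vector between $p-D^{-9}$ and $p$. We use this vector in the sums $Y_I$ below, and round computed values down to the same precision. This preserves all upper bounds. The resulting errors are $o(\xi^2)$, which the slack in our lower bounds absorbs.

\subsection{Estimator 1: Passing On Increments}

\begin{lemma}\label{lem:est1}
For weights as in Lemma~\ref{lem:level}, there is a sparse estimator with outputs $Z_1^0,\dots,Z_1^T$ such that w.h.p.\ $Z_1^t\le\opt(F^t)$ for all $t$, and for every path the numbers $Z_1^t+3\xi$ satisfy (F1) for $t\ge0$.
\end{lemma}

\begin{proof}
Write $\Delta^t=F^t-F^{t-1}$. For $0\le k\le2\Lambda$, let $E_{t,k}$ be the set of edges with $1/2<2^k\Delta^t(e)\le1$, and put
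\[ S_{t,k}(p)=\sum_{e\in E_{t,k}}2^k\Delta^t(e)\,p(e). \]
A \emph{guess} specifies, for every $0\le t\le T$, a multiple $q_t\in[0,1]$ of $\xi$ and numbers $s_{t,k}\le R$, each of which is $0$ or of the form $\frac12(1+1/\Lambda)^z$ with an integer $z\ge0$. The number of guesses is $2^{O(T\Lambda\log\Lambda)}\le n^{1/a}$, since $T=O(\log n/(a^3\Lambda))$.

Mark each anchor independently with probability $\rho=(\log^6n)/R$. In round $t$ we do the following.
\begin{enumerate}
\item For each guess, let $p_t$ maximize $\Ent$ among the flows $p$ with $\langle p,F^\tau\rangle\ge Rq_\tau$ and $S_{\tau,k}(p)\ge s_{\tau,k}$ for all $0\le\tau<t$ and all $k$. Skip the guess if there is no such flow.
\item For an anchor $I$, let $Y_I$ be the sum of $p_t(e)F^t(e)$ over the edges with anchor $I$. Compute $\frac1{\rho R}\sum_{I\text{ marked}}Y_I-\xi$.
\item Output the largest of these values as $Z_1^t$.
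\end{enumerate}

\subparagraph*{Sparsity:}
Call a position live if it is near a marked interval. This has probability $O(\rho\log n)$, and Step 2 reads only edges with marked anchors.

\subparagraph*{Upper Bound:}
The numbers $Y_I\in[0,1]$ do not depend on the marks and sum to at most $R$. By Chernoff and union bounds, w.h.p.\ every value in Step 2 lies between $\langle p_t,F^t\rangle/R-\frac32\xi$ and $\langle p_t,F^t\rangle/R\le\opt(F^t)$.

\subparagraph*{Lower Bound:}
Fix a path $P=(e_1,\dots,e_R)$. Take the guess obtained by rounding $\langle P,F^t\rangle/R$ and $S_{t,k}(P)$ down to allowed values. Then $P$ is always feasible, and
\[ s_{t,k}\ge(1-1/\Lambda)S_{t,k}(P)\ge|P\cap E_{t,k}|/4. \]
Let $\gamma_{t,k}=\min\{1,S_{t,k}(p_t)/s_{t,k}\}$, or $1$ if $s_{t,k}=0$. Let $\psi(\gamma)=\ln(1/\gamma)-1+\gamma$.

The function $\varphi(\alpha',\alpha)=\alpha'\ln(\alpha'/\alpha)-\alpha'+\alpha$ is nonnegative, homogeneous and subadditive, and it increases in $\alpha'$ for $\alpha'\ge\alpha$. Using \eqref{eq:pyth}, the bound $2^k\Delta^t(e)\le1$ on $E_{t,k}$, and $S_{t,k}(p_{t+1})\ge s_{t,k}$, we get
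\[ \Ent(p_t)-\Ent(p_{t+1})\ge\sum_e\varphi\big(p_{t+1}(e),p_t(e)\big)\ge\sum_k\varphi\big(S_{t,k}(p_{t+1}),S_{t,k}(p_t)\big)\ge\sum_k s_{t,k}\,\psi(\gamma_{t,k}). \]
Put $\gamma'_{i,t}=\gamma_{t,k}$ if $e_i\in E_{t,k}$, and $\gamma'_{i,t}=1$ if $\Delta^t(e_i)=0$. Put $\psi_{i,t}=\psi(\gamma'_{i,t})$. Since $0\le\Ent\le R\ln D$, summing over $t$ gives $\Ex_i\sum_t\psi_{i,t}\le4\ln D\le H$. Moreover, with $q_{-1}=0$,
\[ \frac{\langle p_t,F^t\rangle}R\ge q_{t-1}+\frac1R\sum_k2^{-k}S_{t,k}(p_t)\ge\Ex_i\Big[F^{t-1}(e_i)+(1-1/\Lambda)\,\gamma'_{i,t}\,\Delta^t(e_i)\Big]-\xi. \]
Finally, $\psi(\gamma)-\beta\ln(1/\gamma)$ is minimized at $\gamma=1-\beta$, where it is at least $-\beta^2$. Thus $\gamma\ge e^{-\beta}e^{-\psi(\gamma)/\beta}$, and (F1) follows for $\beta\ge1/\Lambda$.
\end{proof}

\subsection{Estimator 2: Small Loss in a Few Rounds}

\begin{lemma}\label{lem:est2}
There is a sparse estimator that, given $s\le\Lambda^{15}$ weight functions $W^1,\dots,W^s$ with values in $[\xi,3]$, outputs positive numbers $z^1,\dots,z^s$ with the following guarantee. W.h.p.\ $z^\nu\le\opt(W^\nu)$ for all $\nu$, and every path $e_1,\dots,e_R$ satisfies
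\[ \sum_\nu\ln z^\nu\ge\sum_\nu\Ex_i\ln W^\nu(e_i)-O(a^5). \]
\end{lemma}

\begin{proof}
Set $u=\lceil\Lambda/a\rceil$, $\delta=2^{-a}$, $\rho=2^{3a}/m$ and $m'=m-2$. Repeat each weight function $u$ times, obtaining weights $w^\tau$ for the \emph{steps} $\tau=1,\dots,su$.

A \emph{$0$-span} is an edge. For $j\ge1$, consider a pair of vertices $(c,c')$ with $c'$ reachable from $c$. It is a \emph{$j$-span} if they are $m^j$ layers apart, and a \emph{$j$-core} if they are $m'm^{j-1}$ layers apart. A $j$-span \emph{contains} the $j$-cores obtained from a path between its endpoints by removing the first and last $m^{j-1}$ edges. Each $j$-core $(c,c')$ defines a layered graph of length $m'$: cut all paths from $c$ to $c'$ after every $m^{j-1}$ edges, and take the resulting $(j-1)$-spans as edges.

One \emph{run} of the estimator extends $w^\tau$ to cores and spans, always clipping values to $[\xi,3]$. For each $j\in[\Lambda]$, it $j$-marks every anchor independently with probability $\rho$. The value of a $j$-core in step $\tau$ is defined from the graph of the core as follows.
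\begin{enumerate}
\item Let $p_\tau$ be the flow maximizing $f_\tau(p)=\Ent(p)+\sum_{\tau'<\tau}\langle p,\ln\widetilde w^{\tau'}\rangle$. For an anchor $I$, let $Y_I$ be the sum of $p_\tau(e)w^\tau(e)$ over the edges with anchor $I$.
\item Let $k(\lambda)$ be the number of $j$-marked anchors with $Y_I>\lambda$. The value of the core is
\[ w^\tau(c,c')=\frac1{(1+\delta)m'}\int_0^\infty\max\{0,\;k(\lambda)/\rho-\delta m\}\,d\lambda. \]
\item The following is needed only in later steps. Call the $3\delta m$ anchors with the largest $Y_I$ \emph{heavy}, and let $\bar w^\tau=\max\{\xi,\frac1{m'}\sum_{I\text{ not heavy}}Y_I\}$. Set $\widetilde w^\tau(e)=\bar w^\tau$ if the anchor of $e$ is heavy, and $\widetilde w^\tau(e)=w^\tau(e)$ otherwise.
\end{enumerate}
The value of a $j$-span is $m'/m$ times the largest value of a core that it contains. The \emph{result} of the step is $m'/m$ times the largest value of a $\Lambda$-core. We perform $\lceil\log^3n\rceil$ independent runs. The output $z^\nu$ is $e^{-2\delta\Gamma}$ times the geometric mean of the results, over all runs and the $u$ steps belonging to $W^\nu$.

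\subparagraph*{Sparsity:}
We evaluate recursively, store all values, and so use time $Q^{O(1)}$. A core in step $\tau$ calls a span in the same step only if the anchor of the span is marked. Hence $W^\nu(e)$ is read for $z^\nu$ only if there are nested spans, one for each $j=0,\dots,\Lambda-1$ and starting with $e$, all but $u$ of which have marked anchors. Every position in the range of $e$ is near all these anchors, whose lengths are within a factor $4Q$.

Accordingly, call a position live if there are a run and a power of two $\lambda\le n$ such that, for all but $u$ values of $j$, the position is near a $j$-marked interval with length in $[\lambda,4Q\lambda]$. This has probability at most
\[ O(\log^4n)\cdot2^\Lambda\cdot O(\rho\log Q)^{\Lambda-u}=R^{-1+O(1/a)}. \]

\subparagraph*{Upper Bound:}
Call a run \emph{good} if for every core, every step and every $l$, the number of marked anchors among the $l$ anchors with the largest $Y_I$ is within $\delta\rho(l+m)$ of $\rho l$. Ties are broken in a fixed order. The numbers $Y_I$ of a $j$-core do not depend on the $j$-marks. So each of these $Q^{O(1)}$ conditions fails with probability at most $2\exp(-\delta^2\rho m/3)=2\exp(-2^a/3)$, and a run is good with probability at least $1-\delta$. W.h.p.\ all but a $2\delta$ fraction of the runs are good.

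In a good run, if $l$ anchors have $Y_I>\lambda$, then $k(\lambda)/\rho-\delta m$ lies between $(1-\delta)(l-3\delta m)$ and $(1+\delta)l$. Integrating gives
\begin{equation}\label{eq:trim}
(1-2\delta)\,\bar w^\tau\le w^\tau(c,c')\le\langle p_\tau,w^\tau\rangle/m'.
\end{equation}
By induction on $j$, the value of each core or span is at most the best average weight of a path between its endpoints. Clipping does no harm, as all weights lie in $[\xi,3]$. Thus the results of good runs are at most $\opt(w^\tau)$. The logarithms of all results lie in an interval of length $\Gamma$, so the factor $e^{-2\delta\Gamma}$ compensates for the other runs.

\subparagraph*{Lower Bound:}
Fix a good run, and first consider one core. By \eqref{eq:pyth}, Jensen's inequality, and $\langle p_\tau,\widetilde w^\tau\rangle\le(m'+3\delta m)\bar w^\tau$,
\[ f_{\tau+1}(p_{\tau+1})-f_\tau(p_\tau)\le\sum_ep_{\tau+1}(e)\ln\frac{p_\tau(e)\widetilde w^\tau(e)}{p_{\tau+1}(e)}\le m'\ln\frac{\langle p_\tau,\widetilde w^\tau\rangle}{m'}\le m'\ln\bar w^\tau+3\delta m. \]
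Any flow $p^*$ puts weight at most $3\delta m$ on heavy anchors, so $\langle p^*,\ln\widetilde w^\tau\rangle\ge\langle p^*,\ln w^\tau\rangle-3\delta m\Gamma$. Summing over $\tau$, and using $f_{su+1}(p_{su+1})\ge f_{su+1}(p^*)$ and \eqref{eq:trim}, we obtain
\begin{equation}\label{eq:regret}
\sum_\tau\ln w^\tau(c,c')\ge\frac1{m'}\sum_\tau\langle p^*,\ln w^\tau\rangle-\frac{\Ent(p_1)-\Ent(p^*)}{m'}-O(su\delta\Gamma).
\end{equation}

Now fix a path $P$ with vertices $c_0,\dots,c_R$. For a uniformly random integer $\zeta\in[0,m^{\Lambda-1})$, \emph{select} the $\Lambda$-core on $P$ that starts at $c_\zeta$. Recursively, cut each selected $j$-core along $P$ into $m'$ spans. If $j\ge2$, select in each span the $(j-1)$-core on $P$; if $j=1$, select these edges. There are $(m')^{\Lambda-j}$ selected $j$-cores. Their inner cuts are in distinct layers congruent to $\zeta$ modulo $m^{j-1}$.

Let $C(i,r)$ be the set of vertices in layer $i$ that lie on a path from $c_{\max\{0,i-r\}}$ to $c_{\min\{R,i+r\}}$. This set grows with $r$. Therefore the numbers
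\[ \Delta_j(i)=\ln|C(i,m^j)|-\ln|C(i,m^{j-2})|\qquad(j\ge2) \]
are nonnegative, and $\sum_j\Delta_j(i)\le2\ln D$.

For a selected $j$-core with $j\ge2$, define $p^*$ by choosing, independently at each inner cut $i$, a uniformly random vertex of $C(i,m^{j-2})$. Two consecutive chosen vertices are connected through $P$, and the span they form contains the selected $(j-1)$-core between them. Its value is thus at least $m'/m$ times the value of that core. Summing over the inner cuts, we have $\Ent(p^*)=2\sum_i\ln|C(i,m^{j-2})|$. All vertices of the core's graph at cut $i$ belong to $C(i,m^j)$, so $\Ent(p_1)-\Ent(p^*)\le2\sum_i\Delta_j(i)$.

Average the entropy term of \eqref{eq:regret} over the selected $j$-cores and over $\zeta$. Since $(m')^\Lambda\ge R/2$, this average is at most
\[ \frac{2}{(m')^{\Lambda-j+1}\,m^{j-1}}\sum_{i=1}^{R-1}\Delta_j(i)\le\frac4R\sum_{i=1}^{R-1}\Delta_j(i). \]
These bounds sum to at most $8\ln D$ over $j\ge2$. For $j=1$ we let $p^*$ follow $P$, and the entropy term is at most $\ln D$. Fix a $\zeta$ for which the total is at most $9\ln D$, and chain \eqref{eq:regret} from $j=\Lambda$ down to $j=1$. The selected edges are all but an $O(\Lambda/m)$ fraction of $P$, and $1/m\le\delta$. Hence the logarithms of the results of the run sum to at least
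\[ \sum_\tau\Ex_i\ln w^\tau(e_i)-9\ln D-O(\Lambda su\delta\Gamma). \]
The last term is $o(1)$, as is the effect of the bad runs and of the factor $e^{-2\delta\Gamma}$. Dividing by $u$ proves the lemma, because $(\ln D)/u=O(a^5)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:level}]
For a round $t_0\ge-1$ and a multiple $\sigma\in[-2R,R]$ of $\xi$, build the following graph. Its vertices are pairs $(c,\sigma')$ of an original vertex and a multiple $\sigma'\in[-2R,R]$ of $\xi$, with the position of $c$. For each original edge $e$ from $c$ to $c'$ and each multiple $b\in[-2,F^{t_0}(e)-\xi]$ of $\xi$, there is an edge from $(c,\sigma')$ to $(c',\sigma'+b)$. In round $t>t_0$ this edge has weight $F^t(e)-b\in[\xi,3]$. The source has second component $0$ and the sink has second component $\sigma$. Every path has average weight exactly $\sigma/R$ less than the original path below it.

For each such graph that has a path, and all $t_0<t_1<\dots<t_s\le T$ with $s\le\Lambda^{15}$, run Lemma~\ref{lem:est2} on the weights of rounds $t_1,\dots,t_s$, always with the same coins. Call $\sigma/R+z^\nu$ a \emph{candidate} for round $t_\nu$. It does not depend on $t_{\nu+1},\dots,t_s$. There are $2^{\Lambda^{O(1)}}$ candidates, and w.h.p.\ each candidate for round $t$ is at most $\opt(F^t)$.

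Put $Z^t=0$ for $t<0$. For $t\ge0$, let $Z^t$ be the maximum of $Z^{t-1}$, $Z_1^t$ and the candidates for round $t$, capped at $1$ and rounded down to a multiple of $\xi$. With the union of the two sets of live positions, this estimator is sparse. The upper bound holds, and so does (F1), by Lemma~\ref{lem:est1}.

In (F2), the terms with $t_\nu<0$ satisfy the inequality without loss by concavity. So we may drop them and assume $t_0\ge-1$. Round each $b_i$ down to a multiple $b_i'$ of $\xi$ and take $\sigma=\sum_ib_i'$. The given path lifts to a path with weights $F^t(e_i)-b_i'\ge F^t(e_i)-b_i$, and $Z^{t_\nu}+2\xi-\Ex_ib_i\ge z^\nu$. Lemma~\ref{lem:est2} now gives (F2).
\end{proof}

\subsection{Propagation Through Many Levels}

A \emph{hierarchy} is a rooted tree whose leaves all have the same depth, at most $h^2$. Every node $v$ has a profile $X_v$ with values in $[0,3/2]$, and the profile of every inner node follows those of its children. Random descendants are chosen by repeatedly moving to a uniformly random child. Inequality~\eqref{eq:lag} moves progress to the root within $h^2$ rounds. The next lemma does so within $T=O(h^2/a)$ rounds.

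\begin{lemma}[Propagation]\label{lem:prop}
In every hierarchy, $X_{\mathrm{root}}^T\ge\Pr_w[X_w^{\ell h}\ge1]-O(1/a)$, where $w$ is a random leaf.
\end{lemma}

We first show that some fraction of any progress crosses $h$ levels within $\ell$ rounds.

\begin{lemma}\label{lem:weak}
There is $K=e^{O(a^6)}$, $K\ge1$, such that for every node $v_0$, its random descendant $w$ that is $h$ levels below, and every $t_0\le T-\ell$,
\[ X_{v_0}^{t_0+\ell}\ge\Ex_w\Big[X_w^{t_0-h}+\tfrac1K\big(X_w^{t_0}-X_w^{t_0-h}\big)\Big]-\xi. \]
\end{lemma}

\begin{proof}
For the descendants $w$ put $b_w=X_w^{t_0-h}-\xi$ and $\phi_w=X_w^{t_0}-b_w$. Define $b_v$ and $\phi_v$ for the nodes above them by averaging over children. By \eqref{eq:lag}, both $\phi_v$ and $X_v^t-b_v$ lie in $[\xi,2]$ for $t\ge t_0$. For $0\le s\le\ell$ let
\[ g_v^s=\ln\frac{X_v^{t_0+s}-b_v}{\phi_v},\qquad\text{and let}\qquad\Phi_v=\sum_{s=1}^{\ell}g_v^s. \]
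Each sequence $g_v$ is nondecreasing, lies in $[-\Gamma,\Gamma]$, and increases by at most $\Gamma$ in total. Also $\Phi_w\ge0$.

For an inner node $v$, let $\pi$ be the distribution on its children $i$ proportional to $\phi_i$. Let $\chi_v=\Ex_\pi\ln(\phi_i/\phi_v)\ge0$ be its relative entropy to the uniform distribution. We claim that
\begin{equation}\label{eq:step}
\Phi_v\ge\Ex_\pi\Phi_i-\kappa-O(1)-\Lambda^{34}\chi_v.
\end{equation}
This implies the lemma. Indeed, if we descend from $v_0$ according to the distributions $\pi$, then the expected sum of the $\chi_v$ is $\Ex\ln(\phi_w/\phi_{v_0})\le\Gamma$. Hence $\Phi_{v_0}\ge-O(h\kappa)$ and $g_{v_0}^\ell\ge\Phi_{v_0}/\ell\ge-O(a^6)$, which says $X_{v_0}^{t_0+\ell}\ge b_{v_0}+\phi_{v_0}/K$.

To prove \eqref{eq:step}, let $\bar g^s=\Ex_\pi g_i^s$ and $J^s=\ln\Ex_\pi e^{g_i^s}-\bar g^s\ge0$. Inequality \eqref{eq:lag} reads $g_v^s\ge\bar g^{s-1}+J^{s-1}$, so
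\[ \Phi_v\ge\Ex_\pi\Phi_i-\Gamma+\sum_{s=0}^{\ell-1}J^s. \]
We may therefore assume that $\chi_v\le\Lambda^{-32}$ and $\sum_{s<\ell}J^s\le\Gamma$. By the first assumption and Pinsker's inequality, switching between $\Ex_\pi$ and $\Ex_i$ changes the mean of a quantity bounded by $\Gamma$ by only $O(\Lambda^{-15})$. For the second, note that $e^\alpha\ge1+\alpha+\alpha^2/(2+2\Gamma)$ for $\alpha\ge-2\Gamma$. The variance of $g_i^s$ is at most $\Gamma^2$, so $J^s\ge\Ex_\pi(g_i^s-\bar g^s)^2/(4\Gamma^2)$. Thus
\begin{equation}\label{eq:var}
\Ex_\pi\sum_{s=0}^{\ell-1}(g_i^s-\bar g^s)^2\le4\Gamma^3.
\end{equation}

Let $\eta=\Lambda^{-3}$ and $N=\Lambda^{10}$. Call $s\in[\ell]$ \emph{quiet} if $N\le s\le\ell-N$ and $\bar g^{s+N}-\bar g^{s-N}\le\eta$. At most $2N+2N\Gamma/\eta\le\Lambda^{15}$ indices are not quiet. Applying (F2) to these rounds and switching to $\Ex_\pi$ gives
\[ \sum_{s\text{ not quiet}}g_v^s\ge\sum_{s\text{ not quiet}}\Ex_i\big[g_i^s+\ln(\phi_i/\phi_v)\big]-\kappa\ge\sum_{s\text{ not quiet}}\bar g^s-\kappa-O(1). \]
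For the quiet indices we use (F1) with $\beta=1/\Lambda$. Its coefficient $\theta_{i,s}$ in round $t_0+s$ satisfies $1-\theta_{i,s}\le2/\Lambda+\Lambda\psi_{i,t_0+s}$. By concavity of the logarithm,
\[ \sum_{s\text{ quiet}}g_v^s\ge\sum_{s\text{ quiet}}\bar g^s-\Ex_\pi\lambda_i,\qquad\text{where }\lambda_i=\sum_{s\text{ quiet}}(1-\theta_{i,s})(g_i^s-g_i^{s-1})\le\Gamma. \]
It remains to show $\Ex_\pi\lambda_i=O(1)$. Suppose that child $i$ has $g_i^s-g_i^{s-1}>3\eta$ at some quiet $s$. Then $g_i^s>\bar g^{s+N}+\eta$ or $g_i^{s-1}<\bar g^{s-N}-\eta$. By monotonicity, $g_i$ differs from $\bar g$ by more than $\eta$ at $N$ indices below $\ell$. By \eqref{eq:var}, such children have $\pi$-measure at most $4\Gamma^3/(N\eta^2)=O(1/\Lambda)$, so they contribute $O(1)$. Every other child has
\[ \lambda_i\le\min\Big\{\Gamma,\;2\Gamma/\Lambda+3\eta\Lambda\sum_t\psi_{i,t}\Big\}. \]
The uniform average of the right side is at most $4+3H/\Lambda^2=O(1)$, so its $\pi$-average is $O(1)$ too.
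\end{proof}

\subparagraph*{Particles:}
Suppose that the inner nodes of a tree satisfy inequalities of the form
\begin{equation}\label{eq:linear}
X_v^t\ge\Ex_i\big[(1-\theta_{i,t})X_i^{t-1}+\theta_{i,t}X_i^t\big].
\end{equation}
Consider a particle that moves from a leaf to the root and carries a time. When it leaves node $i$ with time $t$, it keeps this time with probability $\theta_{i,t}$, and is otherwise \emph{delayed} to $t+1$. Its distribution function changes exactly by the expression in brackets in \eqref{eq:linear}. Hence, if each leaf satisfies $X_w^t\ge\sum_k\mu_{w,k}\mathbf 1[t\ge t_{w,k}]$, then by induction
\begin{equation}\label{eq:particles}
X_{\mathrm{root}}^t\ge\Ex_w\sum_k\mu_{w,k}\Pr[\text{a particle starting at $w$ with time $t_{w,k}$ arrives with time at most $t$}].
\end{equation}

\begin{lemma}\label{lem:particle}
Suppose that a particle makes $h$ moves, and in move $k$ it keeps its time $t$ with probability $(1-\beta)e^{-c_{k,t}}$, where $c_{k,t}\ge0$. Then its expected number of delays is at most $\beta h+\sqrt h+\frac2{\ln h}\sum_{k,t}c_{k,t}$.
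\end{lemma}

\begin{proof}
Declare each move a \emph{forced} delay independently with probability $\beta$. This accounts for the term $\beta h$. Condition on the forced moves, and let $f_k$ be their number before move $k$. The particle is in \emph{phase} $l$ while it has had exactly $l$ unforced delays. If it starts with time $t_0$ and is in phase $l$ before move $k$, then its time is $t_0+l+f_k$. Let $B_l=\sum_kc_{k,t_0+l+f_k}$, so that $\sum_lB_l\le\sum_{k,t}c_{k,t}$. Once phase $l$ is reached, it is the last one with probability at least $e^{-B_l}$. So in expectation at most $\sqrt h$ phases with $B_l\le\frac12\ln h$ are reached. The number of other phases is at most $\frac2{\ln h}\sum_lB_l$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:prop}]
By adding copies of the root above it, we may assume that the depth is $h^2$. Leaves have level $0$. For a node $v$ of level $qh$ and an integer $r\le2\ell$, put $Y_v^r=X_v^{rh+q\ell}$. Thus $Y_{\mathrm{root}}^{2\ell}=X_{\mathrm{root}}^T$. We apply Lemma~\ref{lem:particle} first inside each group of $h$ levels, and then across the $h$ groups.

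Let $v$ have level $(q+1)h$, let $w$ be a descendant of level $qh$, and let $t_0=rh+q\ell$. Let $\Psi_{w,r}$ be the sum of the numbers $\psi_{i,t}$ from (F1) over the $h$ tree edges from $w$ to $v$ and over $t\in[t_0,t_0+\ell]$. These intervals are disjoint for different $r$, so $\Ex_w\sum_r\Psi_{w,r}\le hH$. Call $(w,r)$ \emph{bad} if $\Psi_{w,r}>h\ln h/(2a^6)$. For a random $w$, the expected number of bad $r$ is at most $2a^6H/\ln h=O(a^{10})$.

Use (F1) with $\beta=a^{-3}$ as \eqref{eq:linear}. Start one particle of weight $Y_w^{r-1}$ with time $t_0-h$, and one of weight $Y_w^r-Y_w^{r-1}$ with time $t_0$. The first always reaches $v$ with time at most $t_0$. Let $\Theta_{w,r}$ be the probability that the second does so with time at most $t_0+\ell$. By \eqref{eq:particles},
\begin{equation}\label{eq:strong}
Y_v^r\ge\Ex_w\big[Y_w^{r-1}+\Theta_{w,r}(Y_w^r-Y_w^{r-1})\big].
\end{equation}
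The probability $\Theta_{w,r}$ does not change if we set $\psi_{i,t}=0$ outside $[t_0,t_0+\ell]$. If $(w,r)$ is not bad, Lemma~\ref{lem:particle} and Markov's inequality therefore give
\[ 1-\Theta_{w,r}\le\frac1\ell\Big(\frac{2h}{a^3}+\sqrt h+\frac{2a^3\Psi_{w,r}}{\ln h}\Big)\le\frac4{a^2}. \]
Take the convex combination of \eqref{eq:strong} and Lemma~\ref{lem:weak} with coefficients $1-a^{-2}$ and $a^{-2}$. This yields
\[ Y_v^r\ge\Ex_w\big[Y_w^{r-1}+(1-5a^{-2})\,e^{-c_{w,r}}(Y_w^r-Y_w^{r-1})\big]-\xi, \]
where $c_{w,r}=\ln(a^2K)=O(a^6)$ if $(w,r)$ is bad, and $c_{w,r}=0$ otherwise.

Up to the term $\xi$, this is \eqref{eq:linear} for the tree of depth $h$ formed by the levels $qh$. Along the path above a random leaf, the expected sum of all $c_{w,r}$ is $O(ha^{16})$. By Lemma~\ref{lem:particle}, a particle starting at a random leaf with time $r=\ell$ has an expected number of delays of at most
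\[ 5h/a^2+\sqrt h+O(ha^{16}/\Lambda)=O(h/a^2). \]
So it arrives with time at most $2\ell$ with probability $1-O(1/a)$. Give it weight $1$ if its leaf has $Y_w^\ell=X_w^{\ell h}\ge1$, and weight $0$ otherwise. Then \eqref{eq:particles} proves the lemma, as the terms $\xi$ add up to $h\xi\le1/a$.
\end{proof}

\section{Main Algorithm}\label{sec:algo}

We first reduce Theorem~\ref{thm:main} to estimating the length.

\begin{theorem}[Estimating the Length]\label{thm:length}
Given strings $x,y$ of length $n$, in expected time $n^{1+O(1/a)}$ we can compute a number $\widetilde L$ that w.h.p.\ satisfies $(1-O(1/a))L\le\widetilde L\le L$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:length}]
Let $g=\lceil n^{1/\sqrt a}\rceil$. We solve an instance $(x',y')$ of total length $n'$ recursively. If $|x'|\le g$, use dynamic programming in time $O(gn')$. Otherwise we apply Theorem~\ref{thm:length} to pairs of substrings, padded to length $n'$ with non-matching symbols. We abort runs that exceed ten times the expected time bound and take the median of $O(\log n)$ runs. Since $\log\log n'=\Theta(\Lambda)$, each estimate takes time $n'\cdot n^{O(1/a)}$ and w.h.p.\ has relative error at most $\eta$, for some $\eta=\Theta(1/a)$.

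Compute the estimate $\widetilde L$ for $(x',y')$, and return the empty string if $\widetilde L=0$. Otherwise let $\tau=\eta\widetilde L/g$ and split $x'$ into $g$ parts of almost equal length. Fix a part, a starting point in $y'$, and an integer $0\le k\le2g/\eta$. Binary search on the estimates either fails or finds a substring from this starting point whose LCS with the part is at least $k\tau$. If some such substring has LCS at least $k\tau/(1-\eta)$, then the search succeeds and its substring ends no later.

Using this search, a dynamic program records, for every number of parts and every total number $k\le2g/\eta$ of units $\tau$, the earliest end point found in $y'$. Induction along an optimal solution shows that it finds $g$ consecutive substrings of $y'$ whose LCS lengths with the parts sum to at least
\[ (1-\eta)L(x',y')-g\tau\ge(1-2\eta)L(x',y'). \]
We recurse on these $g$ pairs. Each instance uses $g^{O(1)}$ estimates, the instances of one depth have total length at most $2n$, and the depth is $O(\sqrt a)$. So the time is $n^{1+O(1/\sqrt a)}$ and the relative loss is $O(1/\sqrt a)=O(\varepsilon_n)$.
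\end{proof}

We now prove Theorem~\ref{thm:length}. Let $L_0=M/(2n)\le L$. If $L_0<R^2$, we compute $L$ exactly by Lemma~\ref{lem:known}. Otherwise define $d$ by $R^{d+1}\le L_0<R^{d+2}$, so that $1\le d\le h^2$.

\subsection{Boxes and Tables}

A \emph{box} is a product of two nonempty integer intervals $(p,p']\subseteq(0,n]$, its $x$-side and its $y$-side. Let $L(B)$ be the length of a longest chain in the box $B$. A sequence of boxes is \emph{increasing} if each box lies entirely after the previous one in both coordinates.

The \emph{spacing} of an interval $(p,p']$ is the least power of two that is at least $\max\{1,(p'-p)/Q\}$. A box is \emph{canonical} if the endpoints of each side are multiples of the spacing of that side. These multiples form a \emph{grid} of at most $(Q+1)^2$ points on the box, including its boundary. Every box with corners on this grid is again canonical. Each point lies in $Q^{O(1)}$ canonical boxes.

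For $0\le j\le d$, let $S_j$ contain each matching pair independently with probability $\min\{1,R^{-j}\log^2n\}$. For each level $j\in[d]$, fix independent coins for the estimator of Lemma~\ref{lem:level}. We define a table entry $V_j^t(B)\in[0,1]$ for every level $0\le j\le d$, round $t\le T$ and canonical box $B$. It estimates $\min\{1,L(B)/R^j\}$ from below. For a box $C$ we abbreviate
\[ U_j^t(C)=\max\sum_kR^{j_k}\,V_{j_k}^{t-(j-j_k)}(B_k), \]
where the maximum is over all increasing sequences of canonical boxes $B_k\subseteq C$ and all levels $j_k<j$. The algorithm is as follows.
\begin{enumerate}
\item If $t<0$ or $B\cap S_j=\emptyset$, then $V_j^t(B)=0$. Otherwise, if $j=0$, then $V_j^t(B)=1$.
\item In all other cases, $V_j^t(B)$ is the output $Z^t$ of the level-$j$ estimator on the following graph $G_j(B)$. It has a vertex $(i,g)$ in layer $i$ for every $0\le i\le R$ and every grid point $g$ of $B$. The position of this vertex is the $x$-coordinate of $g$. The source is at the lower corner of $B$ and the sink is at the upper corner. For every box $C$ whose lower and upper corners are grid points $g$ and $g'$, and every $i<R$, we add:
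\begin{itemize}
\item for each box $C'\subseteq C$ with corners on the grid, a \emph{direct edge} from $(i,g)$ to $(i+1,g')$ with weight $V_{j-1}^t(C')$;
\item for each $1\le r\le R-i$, a \emph{bypass} from $(i,g)$ to $(i+r,g')$. This is a path of $r$ edges through new vertices, which have the position of $(i,g)$. Each edge has weight $\min\{1,U_j^t(C)/(rR^{j-1})\}$, rounded down to a multiple of $\xi$.
\end{itemize}
\item Output $\widetilde L=U_{d+1}^{T+1}((0,n]^2)$. Entries are evaluated only on request, and then stored.
\end{enumerate}
The graphs and weights meet the requirements of Lemma~\ref{lem:level}. The weights at level $j$ are independent of the coins of that level. So w.h.p.\ the conclusion of Lemma~\ref{lem:level} holds for all graphs $G_j(B)$.

\subparagraph*{Upper Bound:}
In this event $R^jV_j^t(B)\le L(B)$, by induction on $j$. Indeed, the claim for lower levels gives $U_j^t(C)\le L(C)$. A path in $G_j(B)$ describes an increasing sequence of boxes in $B$, so its total weight is at most $L(B)/R^{j-1}$, and its average weight is at most $L(B)/R^j$. In particular $\widetilde L\le L$.

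\subparagraph*{Running Time:}
An entry of level $j$ and round $t$ makes two kinds of requests, both to sub-boxes. It requests entries of levels $j'<j$ in rounds at most $t-(j-j')$. It also requests entries of level $j-1$ in round $t$, but only if their whole $x$-side is live at level $j$. By induction from the top, if $V_j^t(B)$ is requested with $t\ge0$, then each position of the $x$-side of $B$ is live at all but at most $T-t$ of the levels $j+1,\dots,d$.

Call a position \emph{$j$-relevant} if it is live at all but at most $T$ of these levels. The levels have independent coins, so this has probability at most
\begin{equation}\label{eq:relevant}
2^d\cdot R^{-(1-O(1/a))(d-j-T)}\le R^{j-d}\,n^{O(1/a)}.
\end{equation}
We determine the relevant positions in time $n^{1+O(1/a)}$. We generate only those points of $S_j$ whose $x$-coordinate is $j$-relevant, by taking geometrically distributed jumps in the list of occurrences of the symbol in $y$. Over all $j$, their expected number is at most $MR^{-d}n^{O(1/a)}\le n^{1+O(1/a)}$, since $M<2nR^{d+2}$.

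For each generated point of $S_j$, list at level $j$ all canonical boxes containing it. A requested entry of an unlisted box is zero and can be ignored. We also register each listed box with the $Q^{O(1)}$ canonical boxes containing it. Then $U_j^t(C)$ is a heaviest increasing sequence among the listed boxes in $C$, which a sweep with a prefix-maximum structure finds in near-linear time. Together with the calls to the estimator, this takes time $n^{O(1/a)}$ per listed box. The expected total time is $n^{1+O(1/a)}$.

\subsection{Decomposing an LCS}

This subsection is used only in the analysis. Fix a longest chain $c_1,\dots,c_L$, and let $c_0=(0,0)$ and $\hat R=R+2$. The \emph{hull} of an index interval $(i,i']$ is the box with corners $c_i$ and $c_{i'}$.

For an integer shift $\zeta\in[0,\hat R^d)$, the \emph{cells} of level $d$ are the intervals $(\zeta+k\hat R^d,\zeta+(k+1)\hat R^d]$ contained in $(0,L]$. A cell of level $j\ge1$ is split into $\hat R$ equal parts. The first and last parts are its \emph{margins}. The other $R$ parts are cells of level $j-1$, its \emph{children}. Cells of level $0$ are \emph{leaves}. Since $L\ge R^{d+1}$, the number of leaves is at least
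\begin{equation}\label{eq:leaves}
(L/\hat R^d-2)R^d\ge(1-2d/R-2/R)L\ge(1-1/a)L.
\end{equation}

\begin{lemma}\label{lem:frames}
We can choose $\zeta$, a set of \emph{tame} cells, and a canonical box $B_v$ for every tame cell $v$, as follows.
\begin{enumerate}
\item All leaves are tame, and no cell of level $1$ is tame.
\item The box $B_v$ lies in the hull of $v$ and contains the hulls of all children of $v$. For a leaf, it contains the matching pair of that leaf.
\item If $v$ and its parent $v'$ are both tame, then the corners of $B_v$ lie on the grid of $B_{v'}$.
\item The average number of non-tame ancestors of a leaf is $O(h^2/a^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a leaf, let $B_v$ be the unit box of its matching pair. For $i\in[L]$, consider the vector
\[ \ext(i,j)=c_{\min\{L,i+\hat R^j\}}-c_{\max\{0,i-\hat R^j\}}. \]
Its two coordinates lie in $[1,n]$ and are nondecreasing in $j$. For $j\ge2$, call $(i,j)$ \emph{steep} if $\ext(i,j+1)>\frac Q2\ext(i,j-2)$ in some coordinate. In each coordinate, the ratios $\ext(i,j+1)/\ext(i,j-2)$ multiply over $j$ to at most $n^3$. So each $i$ has $O(\log n/\log Q)=O(h^2/a^2)$ steep values of $j$.

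Declare a cell of level $j\ge2$ tame if $(i,j)$ is steep for neither of the midpoints $i$ of its two margins. For a random $\zeta$, a given index is such a midpoint with probability at most $2/\hat R^j$, and the cell has $R^j$ leaves. Hence the expected number of pairs of a leaf and a non-tame ancestor is at most $L$ plus twice the number of steep pairs. Together with \eqref{eq:leaves}, this gives Property 4 for some $\zeta$.

We choose the boxes from the top down. For a tame cell $v$ of level $j\ge2$, let $B$ be the box of its parent if there is a tame parent, and the hull of $v$ otherwise. Let $i$ be the midpoint of either margin of $v$. The sides of $B$ have lengths at most $\ext(i,j+1)$, so their spacings are at most $\ext(i,j-2)$. This in turn is at most the side lengths of the hull of the margin. Thus the hull of each margin, including its boundary, contains a point whose coordinates are multiples of the spacings of $B$. We take these two points as the corners of $B_v$. The spacings of $B_v$ divide those of $B$, so $B_v$ is canonical.
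\end{proof}

\subsection{Combining the Pieces}

It remains to prove the approximation guarantee of Theorem~\ref{thm:length}. The box of a tame cell of level $j$ contains at least $R^j$ matching pairs and does not depend on our coins. So w.h.p.\ every such box meets $S_j$. We assume this, and that the conclusion of Lemma~\ref{lem:level} holds for all graphs.

Let $\omega(v)$ be twice the number of non-tame proper ancestors of a cell $v$. If $v$ is tame and has level $j$, define
\[ X_v^t=V_j^{t-\omega(v)}(B_v)+4\xi j. \]
If $v$ is not tame, let $X_v$ be the average of the profiles of its children, which it then follows. All values lie in $[0,3/2]$. We turn the tree below each cell of level $d$ into a hierarchy.

Let $v$ be tame of level $j\ge2$. By Lemma~\ref{lem:frames}, its children determine a path $e_1,\dots,e_R$ in $G_j(B_v)$. A tame child $i$ gives a direct edge with box $B_i$. A maximal run of $r$ non-tame children gives a bypass of length $r$. Its box $C$ extends between the boxes of the neighboring tame children, or to a corner of $B_v$ if there is no such neighbor, so it contains the hulls of the run. By Lemma~\ref{lem:level}, $X_v$ follows the profiles
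\[ \widehat X_i^t=F^{t-\omega(v)}(e_i)+4\xi(j-1). \]
For a tame child we have $\widehat X_i=X_i$.

Now consider a run, and let $w$ range over the topmost tame descendants of its cells. Their boxes form an increasing sequence in $C$. If $w$ has level $j'$, then $j'\le j-2$ and
\[ \omega(w)=\omega(v)+2(j-j'-1)\ge\omega(v)+(j-j'). \]
So $U_j^{t-\omega(v)}(C)$ is at least the sum of the terms $R^{j'}V_{j'}^{t-\omega(w)}(B_w)$. The rounding loss $\xi$ is covered by $j'\le j-2$. Hence, for each $i$ in the run, $\widehat X_i$ is at least the average profile of all children of the cells in the run, and therefore follows these profiles. We replace each cell $i$ of the run by a node with profile $\widehat X_i$, whose children are copies of all these $rR$ subtrees.

Doing this from the bottom up yields a hierarchy, in which a random leaf is a copy of a uniformly random original leaf. A leaf $w$ has $X_w^t=1$ for $t\ge\omega(w)$. By Lemma~\ref{lem:frames} and Markov's inequality, all but an $O(1/a)$ fraction of the leaves have $\omega(w)\le\ell h$. Lemma~\ref{lem:prop} shows that the average of $X_v^T$ over the cells $v$ of level $d$ is $1-O(1/a)$ or more.

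Finally, the boxes of all topmost tame cells form an increasing sequence. Such a cell $w$ of level $j$ enters the output in round $T-(d-j)\ge T-\omega(w)$. With \eqref{eq:leaves} we conclude that
\[ \widetilde L\ge\sum_{v\text{ of level }d}R^d\,(X_v^T-4\xi d)\ge(1-O(1/a))\,L. \]
This proves Theorem~\ref{thm:length}, and with it Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:lis}]
The correctness proof uses only a set of points in $[n]^2$ and a lower bound $L_0$ on its longest chain. For a sequence $z$, take the points $(i,z_i)$ and $L_0=\lambda n$. If $L_0<R^2$, read all $n<R^2/\lambda$ entries. Otherwise we read $z_i$ only if, for some $j$, position $i$ is $j$-relevant and its point is chosen for $S_j$. This depends only on the coins. By \eqref{eq:relevant}, the expected number of such $i$ is at most $nR^{-d}n^{O(1/a)}\le n^{O(1/a)}/\lambda$.
\end{proof}

\end{document}
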